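# Area-minimizing currents near strict unions of planes, and Almgren's question in analytic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almgren asked whether the singular set of an area-minimizing integral current can be a Cantor set of non-integer dimension. Liu showed that it can in smooth metrics, with pairs of planes as tangent cones. For real analytic metrics the question is open. We prove that near a strictly calibrated union of planes, in any dimension and codimension, an area-minimizing current is a sum of smooth sheets. The planes may intersect in any pattern, and no "no holes" hypothesis is made. For two planes the theorem holds exactly when the angle criterion holds strictly. At such a pair we determine all singular sets: arbitrary closed sets in smooth metrics, and precisely the real analytic sets in analytic metrics and in Euclidean space.

## 1. Introduction

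Federer and Fleming [FF] produced area-minimizing representatives of integral homology classes. The general theory of their singularities, due to Almgren [Alm], De Lellis–Minter–Skorobogatova [DMS] and Krummel–Wickramasekera [KW], gives the following.

> *The interior singular set of a $d$-dimensional area-minimizing integral current is countably $(d-2)$-rectifiable.*

A rectifiable set can still be very irregular, and Almgren raised this point in [Br, Problem 5.4].

**Question.** *Can the singular set be a Cantor set, possibly of non-integer Hausdorff dimension?*

For smooth metrics the answer is yes. Liu constructed examples in codimension at least three [L1] and placed them on almost any manifold [L2]. He also showed [L4] that Simon's hypersurfaces with prescribed singular set [S3] are minimizing.

All these constructions use functions vanishing to infinite order, so they say nothing about Euclidean space or analytic metrics. To exclude fractals there, one needs a regularity theorem at cylindrical tangent cones that allows holes in the singular set, because a Cantor set has holes at arbitrarily small scales.

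We prove such a theorem for the *strict* unions of planes of Definition 1.1 below.

**Theorem 1.** *Let $T$ be an area-minimizing integral current in a smooth Riemannian manifold $(M,g)$. Suppose that one tangent cone of $T$ at an interior point $p$ is a strict union of $Q$ planes. Then $p$ has a neighborhood $U$ with the following properties.*

1. *In $U$, the current $T$ is the sum of $Q$ smooth embedded minimal submanifolds, no two of which are tangent. Its singular set is the union of their pairwise intersections.*
2. *If $g_j\to g$ smoothly, and $T_j\to T$ are $g_j$-area-minimizing without boundary near $p$, then (1) holds for $T_j$ in $U$ for all large $j$.*
3. *In (1) and (2), if the metric is real analytic, the singular set in $U$ is a real analytic set. In particular its Hausdorff dimension is an integer.*

Two oriented $d$-planes $P_1,P_2$ have characterizing angles $0\le\theta_1\le\dots\le\theta_d\le\pi-\theta_{d-1}$. By the theorem of Nance [Na] and Lawlor [La], $P_1+P_2$ is area-minimizing if and only if $\theta_d\le\theta_1+\dots+\theta_{d-1}$. For pairs, Theorem 1 is sharp.

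**Theorem 2.** *A pair of distinct oriented $d$-planes is strict if and only if*
$$\theta_d<\theta_1+\dots+\theta_{d-1}.\tag{1.1}$$
*If equality holds instead, then $P_1+P_2$ is a limit of smooth connected area-minimizing submanifolds, and there is no decomposition into sheets.*

At a strict pair, Almgren's question has a complete answer in both categories.

**Theorem 3.** *Let $P_1,P_2\subset\mathbb R^{d+c}$ satisfy (1.1), and let $\ell=\dim(P_1\cap P_2)$. Consider, up to diffeomorphism, the germs of singular sets of area-minimizing currents at points with tangent cone $P_1+P_2$.*

1. *If $c=d-\ell$, the only germ is $\mathbb R^\ell$.*
2. *If $c>d-\ell$, the germs that occur in smooth metrics are exactly those of closed subsets of $\mathbb R^\ell$ containing $0$.*
3. *If $c>d-\ell$, the germs that occur in real analytic metrics are exactly those of real analytic subsets of $\mathbb R^\ell$ containing $0$. All of them occur in flat $\mathbb R^{d+c}$.*

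Along their $j$-th stratum, the examples of [L1, L2] have as tangent cone two planes meeting orthogonally in dimension $j$. Such a pair satisfies (1.1) precisely when $j\le d-3$. A single plane of multiplicity one is also strict. Covering the support by finitely many neighborhoods from Theorem 1 gives the following.

**Corollary.** *Let $T$ be one of the currents of [L2], with all prescribed strata of dimension at most $d-3$. Let real analytic metrics $g_j$ converge smoothly to its metric, and let $T_j\to T$ be $g_j$-area-minimizing cycles. Then $\operatorname{Sing}T_j$ is a real analytic set for all large $j$.*

These results do not settle the analytic question in full. They do not cover cones of higher multiplicity, cones that are not unions of planes, or the equality case of Theorem 2. The equality case includes every minimizing pair meeting in dimension $d-2$.

We now give the precise definitions. We identify an oriented $d$-plane $P\subset\mathbb R^N$ with its unit $d$-vector $\xi$, and write $\mathbf G$ for the set of these $d$-vectors. Put
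$$V(\xi)=\Lambda_{d-1}P\wedge\mathbb R^N=\mathbb R\xi\oplus T_\xi\mathbf G .$$
For a tuple $\boldsymbol\xi=(\xi_1,\dots,\xi_Q)$, put $\operatorname{dist}(\tau,\boldsymbol\xi)=\min_i|\tau-\xi_i|$. Throughout, $2\le d<N$.

**Definition 1.1.** The tuple $\boldsymbol\xi$, or the cone $\mathbf C=\sum_i[\![P_i]\!]$, is *strict* if:

- (S1) the sum of the subspaces $V(\xi_i)$ is direct;
- (S2) there are a constant $d$-form $\phi$ and $c_0>0$ such that $\phi(\xi_i)=1$ for all $i$, and $1-\phi(\tau)\ge c_0\operatorname{dist}(\tau,\boldsymbol\xi)^2$ for all $\tau\in\mathbf G$.

Strictness is an open condition (Fact 2.3). Lemma 5.4 gives strict unions of any number of planes.

**Definition 1.2.** An integral cycle $T$ in an open ball of $\mathbb R^N$ is *$\Lambda$-minimizing* if:

- (A1) $|\int\operatorname{div}_TX\,d\|T\||\le\Lambda\int|X|\,d\|T\|$ for every compactly supported smooth vector field $X$;
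- (A2) $\|T\|(B)\le(1+\Lambda r)\|T+Z\|(B)$ for every relatively compact open ball $B$ of radius $r$ and every integral cycle $Z$ compactly supported in $B$.

The main technical result is the following.

**Theorem 4.** *Let $\mathbf C=\sum_i[\![P_i]\!]$ be strict. For every $\lambda>0$ there is $\varepsilon>0$ with the following property. Suppose that $T$ is $\varepsilon$-minimizing in $B_4$, has flat distance at most $\varepsilon$ from $\mathbf C$ there, and satisfies $\|T\|(B_4)\le\|\mathbf C\|(B_4)+\varepsilon$. Then there are $\lambda$-Lipschitz maps $f_i:P_i\to P_i^\perp$ with $|f_i|\le\lambda$, whose graphs $\Gamma_i$ satisfy*
$$T=\sum_i\Gamma_i,\qquad \|T\|=\sum_i\|\Gamma_i\|\qquad\text{in }B_1 .$$

### 1.1. Brief recall of earlier work

Simon's theory of cylindrical tangent cones [S2] gives $C^{1,\alpha}$ singular strata under a no holes hypothesis. Halavati and Spolaor [HS] show that these strata are analytic.

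Near a pair of planes, a decomposition into two smooth sheets is known under additional structure:

- Becker-Kahn [BK] treats two-valued Lipschitz graphs.
- Becker-Kahn, Minter and Wickramasekera [BMW, §20] treat stationary varifolds under a topological condition in the holes.
- Liu [L3] treats minimizers near a compact intersection of two submanifolds at a large angle, when the boundary is smooth and graphical. He uses Lawlor's vanishing calibrations.

Stationary cycles asymptotic at infinity to a transverse pair of planes are studied by Lee [Le] and Li–Wang [LW]. In Theorem 4 nothing is assumed about $T$ near the intersections of the planes.

### 1.2. Sketch of proof

We run De Giorgi's iteration, in the form familiar from Schoen–Simon [SS] and Evans [Ev], for an excess that measures the distance from the tangent plane to the *nearest* of $Q$ directions. By (S2), this excess is comparable to a calibration deficit. By (S1), the calibration can be adjusted when the $Q$ directions are tilted independently.

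The comparison planes are never required to meet. Hence the iteration can be centered at any point, singular or not, and holes play no role. It shows that the excess is small at every point and every scale, so the exceptional set of a Lipschitz approximation is empty.

For Theorem 2 we average Nance's calibrations over a finite family of spherical polygons. For Theorem 3 we calibrate the sum of two curved minimal sheets.

### 1.3. Overview of the paper

Section 2 collects definitions and elementary facts. Section 3 constructs the Lipschitz approximation. Section 4 proves excess decay and Theorem 4. Section 5 proves Theorem 2, and Section 6 calibrates curved sheets. Section 7 proves Theorems 1 and 3.

## 2. Basic definitions and preliminaries

### 2.1. Currents

Our references are [Fe, S1]. We use the compactness theorems for integral and for minimizing currents, slicing, the isoperimetric inequality and Allard's theorem [All].

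Dilating $B_r(x)$ to $B_1$ turns a $\Lambda$-minimizing cycle into a $\Lambda r$-minimizing one. By (A1), the function $e^{\Lambda r}r^{-d}\|T\|(B_r(x))$ is nondecreasing.

**Fact 2.1.** *Let $M\subset\mathbb R^N$ be a closed smooth submanifold. There is $\Lambda$ such that an area-minimizing current in $M$ is $\Lambda$-minimizing in all small balls that miss its boundary. The constants are uniform for $C^2$-close embeddings.*

Indeed, (A1) follows from the bound on the second fundamental form of $M$. For (A2), project the competitor to $M$. On a small ball of radius $r$ meeting $M$, the nearest point projection is $(1+Cr)$-Lipschitz.

### 2.2. Elementary facts about strict unions

**Fact 2.2.** *If $\boldsymbol\xi$ is strict, then:*

1. *the sum of the spaces $\Lambda_{d-1}P_i$ is direct;*
2. *$\dim(P_i\cap P_l)\le d-2$ for $i\ne l$;*
3. *$\boldsymbol\xi$ is strict in every larger Euclidean space.*

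*Proof.* For (1), wedge a linear relation with a vector lying in no $P_i$, and use (S1). If (2) failed, then $\xi_l\in V(\xi_i)$.

In (3), condition (S1) follows from (1). For (S2), let $\pi$ be the orthogonal projection to $\mathbb R^N$, and write $\pi\tau=a\tau'$ with $a\in[0,1]$ and $\tau'\in\mathbf G$. Then
$$1-\pi^*\phi(\tau)=(1-a)+a\big(1-\phi(\tau')\big),\qquad|\tau-\tau'|^2=2(1-a).\tag{2.1}$$
This gives (S2) for $\pi^*\phi$, with a smaller constant. ∎

**Fact 2.3.** *Let $\boldsymbol\xi^0$ be strict. There are $\rho,C>0$ such that every tuple in*
$$\mathcal K=\{\boldsymbol\xi:\ |\boldsymbol\xi-\boldsymbol\xi^0|:=\max_i|\xi_i-\xi_i^0|\le\rho\}$$
*is strict, with a constant form $\phi_{\boldsymbol\xi}$ satisfying*
$$C^{-1}\operatorname{dist}(\tau,\boldsymbol\xi)^2\le1-\phi_{\boldsymbol\xi}(\tau)\le C\operatorname{dist}(\tau,\boldsymbol\xi)^2\qquad(\tau\in\mathbf G).\tag{2.2}$$

*Proof.* Condition (S1) is open. Since $\xi_i^0$ maximizes $\phi$ on $\mathbf G$, we have $\phi=\langle\xi_i^0,\cdot\rangle$ on $V(\xi_i^0)$. By (S1) we can choose $\phi_{\boldsymbol\xi}$, depending smoothly on $\boldsymbol\xi$ and equal to $\phi$ at $\boldsymbol\xi^0$, such that $\phi_{\boldsymbol\xi}=\langle\xi_i,\cdot\rangle$ on each $V(\xi_i)$.

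Then $1-\phi_{\boldsymbol\xi}$ vanishes to second order at each $\xi_i$. By continuity its Hessian there is uniformly positive, and it is uniformly positive away from small neighborhoods of these points. ∎

### 2.3. Excess and simple balls

In Sections 3 and 4 we fix $\boldsymbol\xi^0$ and $\mathcal K$, with $\rho$ so small that $|\xi_i^0-\xi_l^0|\ge8\rho$ for $i\neq l$. We also take $\lambda\le1/10$ so small that the tangent planes of a $\lambda$-Lipschitz graph lie within $\rho$ of its base plane. For $\boldsymbol\xi\in\mathcal K$, define
$$E(T,\boldsymbol\xi,B_r(x))=r^{-d}\int_{B_r(x)}\operatorname{dist}(\vec T,\boldsymbol\xi)^2\,d\|T\|,\qquad \mu_i=\|T\|\,\llcorner\,\{|\vec T-\xi_i^0|<2\rho\}.$$
We have $\operatorname{dist}(\vec T,\boldsymbol\xi)=|\vec T-\xi_i|$ at $\mu_i$-almost every point. On the remainder $\|T\|-\sum_i\mu_i$ we have $\operatorname{dist}(\vec T,\boldsymbol\xi)\ge\rho$.

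**Definition 2.4.** A ball $B_r(x)$ is *simple* if $\mu_i(B_r(x))\le\frac32\omega_dr^d$ for every $i$.

## 3. Lipschitz approximation by $Q$ graphs

### 3.1. Limits of cycles with small excess

**Lemma 3.1.** *Let $T_j$ be integral cycles in a ball, with locally bounded mass. Suppose that $\boldsymbol\xi^j\to\boldsymbol\xi$ in $\mathcal K$ and that $\int\operatorname{dist}(\vec T_j,\boldsymbol\xi^j)^2\,d\|T_j\|\to0$ locally. Along a subsequence, $\mu_i^{T_j}\to\mu_i$ and $T_j\to\sum_i\xi_i\mu_i$. Each $\mu_i$ is the area measure of a locally finite sum of affine planes parallel to $P_i$, with positive integer multiplicities.*

*Proof.* Take weak limits $\mu_i$. The excess hypothesis gives $T_j\to T=\sum_i\xi_i\mu_i$, and $T$ is an integral cycle by compactness. Evaluating on $\phi_{\boldsymbol\xi}$ shows that $\|T\|=\sum_i\mu_i$.

The boundary of $\xi_i\mu_i$ is a distribution with values in $\Lambda_{d-1}P_i$. By Fact 2.2(1), each of these boundaries vanishes. So $\mu_i$ is invariant along $P_i$, and locally $\mu_i=\mathcal H^d\otimes\sigma_i$ for a measure $\sigma_i$ on $P_i^\perp$.

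The $d$-density of $\mu_i$ at $(x,z)$ is $\sigma_i(\{z\})$. Since $\mu_i\le\|T\|$, this density is positive $\mu_i$-almost everywhere. Hence $\sigma_i$ is atomic. Planes of different directions meet in null sets, so the atoms are multiplicities of $T$ and are therefore integers. ∎

Fix $\sigma\in(0,\frac14)$ with $2(1-16\sigma^2)^{d/2}>\frac32$.

**Lemma 3.2.** *For every $\eta>0$ there is $\varepsilon(\eta)>0$ with the following property. Let $T$ be an integral cycle in a simple ball $B_r(x)$, with $E(T,\boldsymbol\xi,B_r(x))\le\varepsilon(\eta)$ for some $\boldsymbol\xi\in\mathcal K$. Then there are measures $\pi_i$, each either zero or the area measure of one affine plane parallel to $P_i$, such that*
$$|\mu_i(B)-\pi_i(B)|\le\eta r^d\qquad\text{for all open or closed balls }B\subset B_{4\sigma r}(x).$$

*Proof.* Take $B_r(x)=B_1$ and argue by contradiction. Simplicity and the excess bound control the mass, so Lemma 3.1 applies.

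The limit satisfies $\mu_i(B_1)\le\frac32\omega_d$. By the choice of $\sigma$, at most one plane parallel to $P_i$, counted with multiplicity, meets $B_{4\sigma}$. The limit measures vanish on spheres, so the convergence is uniform over balls in $B_{4\sigma}$. ∎

### 3.2. Construction of the graphs

**Assumption 3.3.** Assume that:

- $T_j$ is $\Lambda_j$-minimizing in $B_4$, and $\Lambda_j\to0$;
- $\boldsymbol\xi^j\to\boldsymbol\xi$ in $\mathcal K$, and $e_j:=\int_{B_3}\operatorname{dist}(\vec T_j,\boldsymbol\xi^j)^2\,d\|T_j\|\to0$;
- for some $I\subset\{1,\dots,Q\}$, possibly empty, $\mu_i^{T_j}\to\mathcal H^d\llcorner P_i$ if $i\in I$, and $\mu_i^{T_j}\to0$ otherwise.

Define the constants
$$\kappa=2^{-d-1}\omega_d,\qquad\gamma=\tfrac12\kappa(\lambda/8)^d,\qquad\eta=\min\{\gamma\sigma^d,\tfrac12\omega_d\sigma^{2d}\},\qquad\varepsilon_1=\min\{\varepsilon(\eta),\tfrac12\omega_d\rho^2\},$$
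and the exceptional set
$$W_j=\{x\in\overline B_2:\ E(T_j,\boldsymbol\xi^j,B_r(x))>\varepsilon_1\text{ for some }r\le1\}.$$

**Lemma 3.4.** *Under Assumption 3.3, for large $j$ and each $i\in I$ there are a $\lambda$-Lipschitz map $f_{i,j}:P_i^j\to(P_i^j)^\perp$ with graph $\Gamma_{i,j}$, and a closed set $G_{i,j}\subset\Gamma_{i,j}$, such that:*

1. *$\sup|f_{i,j}|\to0$;*
2. *$T_j=T_j\llcorner W_j+\sum_{i\in I}\Gamma_{i,j}\llcorner G_{i,j}$ in $B_1$, and the summands are mutually singular;*
3. *$\mathcal H^d(B_1\cap\Gamma_{i,j}\setminus G_{i,j})\le C\|T_j\|(W_j)\le Ce_j$.*

*Proof.* We drop the index $j$. Call the points of the closed set $\overline B_2\setminus W$ *good*.

*Step 1: the size of $W$.* Each $x\in W$ has a radius $r_x$ with $\varepsilon_1r_x^d<\int_{B_{r_x}(x)}\operatorname{dist}(\vec T,\boldsymbol\xi)^2\,d\|T\|$. These radii are uniformly small, and monotonicity gives $\|T\|(B_{5r_x}(x))\le Cr_x^d$. Vitali's covering lemma yields $\|T\|(W)\le Ce$.

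*Step 2: all scales at a good point $x$.* The ball $B_1(x)$ is simple for large $j$, uniformly in $x$. If $B_r(x)$ is simple, Lemma 3.2 and the bound $\eta\le\frac12\omega_d\sigma^{2d}$ show that the concentric balls with radii in $[\sigma^2r,\sigma r]$ are simple. By induction, $B_r(x)$ is simple for every $r\le\sigma$.

Apply Lemma 3.2 to $B_{r/\sigma}(x)$. For every $r\le\sigma^2$ we obtain measures $\pi_i$ with
$$|\mu_i(B)-\pi_i(B)|\le\gamma r^d\qquad\text{for all balls }B\subset B_{4r}(x).\tag{3.1}$$

*Step 3: sorting the good points.* Let $G_i$ be the closed set of good points $x$ such that
$$\mu_i(\overline B_r(x))\ge\kappa r^d\tag{3.2}$$
for all $r\le\sigma^2$.

Suppose that a good point satisfies (3.2) at radius $r/2$. By (3.1), the plane of $\pi_i$ meets $\overline B_{r/2}(x)$. Hence $\pi_i(\overline B_r(x))\ge2\kappa r^d$, and (3.2) holds at radius $r$. It follows that every good point at which $\mu_i$ has density at least one lies in $G_i$.

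At $\|T\|$-almost every good point, Lebesgue differentiation gives $\operatorname{dist}(\vec T,\boldsymbol\xi)<\rho$. There exactly one $\mu_i$ has nonzero density. This density is the multiplicity of $T$, and it equals one by Step 2. Conversely, (3.2) implies $\mathcal H^d\llcorner G_i\ll\mu_i$.

So, up to null sets, the good part of $T$ is the disjoint union of the sets $G_i$. On $G_i$ it has multiplicity one and $|\vec T-\xi_i|<\rho$.

*Step 4: $G_i$ lies on a graph.* By (3.2) and the convergence of $\mu_i$, the set $G_i$ is empty for $i\notin I$ and large $j$. For $i\in I$, we have $\sup_{G_i}\operatorname{dist}(\cdot,P_i)\to0$.

Let $x,x'\in G_i$ and $r=|x-x'|\le\sigma^2$. The closed balls of radius $\lambda r/8$ around $x$ and $x'$ both have $\mu_i$-measure greater than $\gamma r^d$. By (3.1), one plane parallel to $P_i$ meets both. So the component of $x-x'$ normal to $P_i$ has length at most $\lambda r/4$. For $r>\sigma^2$, the same bound follows from the small height.

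Thus $G_i$ is a $\lambda$-Lipschitz graph over a subset of $P_i$. Extend it by Kirszbraun's theorem, and compose with the projection to a small ball of $P_i^\perp$. This gives (1), and Step 3 gives (2).

*Step 5: the rest of the graph.* Let $z\in B_1\cap\Gamma_i\setminus G_i$. Let $x\in G_i$ be a nearest point to $z$, and put $r=|z-x|$. By Steps 1 and 3, $\mathcal H^d\llcorner G_i\to\mathcal H^d\llcorner P_i$ in $B_2$. So $r\le\sigma^2$ for large $j$, uniformly in $z$.

The plane in (3.1) passes within $\lambda r/8$ of $x$, and hence within $r/4$ of $z$. Therefore
$$\mu_i(B_{r/2}(z))\ge\tfrac12\omega_d(r/4)^d .$$
This ball misses $G_i$, so its $\mu_i$-measure is carried by $W$. Since $\mathcal H^d(\Gamma_i\cap B_{5r/2}(z))\le Cr^d$, Vitali's lemma gives (3). ∎

## 4. Excess decay and proof of Theorem 4

**Lemma 4.1.** *There are $\varepsilon_2,\theta_0>0$ with the following property. Let $T$ be $\Lambda$-minimizing in $B_1$, with $\Lambda>0$. Suppose that $B_1$ is simple, $|\boldsymbol\xi-\boldsymbol\xi^0|\le\rho/2$, and*
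$$\mathcal E:=E(T,\boldsymbol\xi,B_1)+\Lambda^{1/2}\le\varepsilon_2 .$$
*Then there are $\theta\in[\theta_0,\frac12]$ and $\boldsymbol\xi'\in\mathcal K$ such that $B_\theta$ is simple and*
$$|\boldsymbol\xi'-\boldsymbol\xi|\le\mathcal E^{1/4},\qquad E(T,\boldsymbol\xi',B_\theta)+(\Lambda\theta)^{1/2}\le\tfrac12\mathcal E .$$

*Proof.* Suppose that $T_j,\boldsymbol\xi^j$ are counterexamples for $\varepsilon_2=\theta_0=1/j$. It suffices to find one fixed radius that works for all large $j$ along a subsequence.

Apply Lemma 3.1. By simplicity, the limit has at most one plane of each direction through $0$, and that plane has multiplicity one. Let $I$ index these planes. Choose $s<\frac14$ so that no other plane of the limit meets $B_{4s}$, and dilate by $1/s$.

Assumption 3.3 now holds, with $e_j\le C\mathcal E_j$ and $\Lambda_j\le\mathcal E_j^2$. Here and below, $C$ may depend on $s$, but not on $j$ or on the parameters $\theta,t$. Take the graphs of Lemma 3.4. The cycle $R_j=T_j-\sum_i\Gamma_{i,j}$ satisfies
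$$\|R_j\|(B_1)\le C\mathcal E_j.\tag{4.1}$$

*Step 1: harmonic limits.* Identify $P_i^j$ with $P_i$ by rotations tending to the identity. Let $D_i=P_i\cap B_{1/2}$, let $\bar f_{i,j}$ be the mean of $f_{i,j}$ on $D_i$, and put
$$u_{i,j}=\mathcal E_j^{-1/2}(f_{i,j}-\bar f_{i,j}).$$
On $G_{i,j}$ we have $|\nabla f_{i,j}|\le C\operatorname{dist}(\vec T_j,\boldsymbol\xi^j)$, and the rest of the graph has measure at most $C\mathcal E_j$. So $u_{i,j}$ is bounded in $W^{1,2}(D_i)$. Along a subsequence, $u_{i,j}\to h_i$ weakly in $W^{1,2}$ and strongly in $L^2$, and $|\nabla u_{i,j}|^2dx$ converges to a measure $\nu_i$.

Let $\zeta$ be a smooth $P_i^\perp$-valued map, compactly supported in $D_i\setminus\bigcup_{l\ne i}P_l$. Extend it constantly in the normal directions near $P_i$, and cut it off away from the other planes. Using this vector field in (A1), together with Lemma 3.4, gives
$$\int\nabla f_{i,j}\cdot\nabla\zeta=O(\mathcal E_j+\Lambda_j)=o(\mathcal E_j^{1/2}).$$
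So $h_i$ is harmonic away from the other planes. By Fact 2.2(2), they meet $P_i$ in a set of zero capacity. Hence $h_i$ is harmonic in $D_i$.

Put $L_i=\nabla h_i(0)$. For $i\in I$, let $\xi_i'$ be the graph of $\mathcal E_j^{1/2}L_i$ over $P_i^j$. Leave the other directions unchanged, and write $\phi'=\phi_{\boldsymbol\xi'}$. For large $j$ we have $|\boldsymbol\xi'-\boldsymbol\xi^j|\le\mathcal E_j^{1/4}$.

*Step 2: a competitor.* Fix $\theta<\frac18$, and choose $r\in(\theta,2\theta)$ with $\nu_i(\partial B_r)=0$ for all $i$. Let $0<t<(r-\theta)/2$. Take a cutoff $\chi$ on $P_i$ that equals $1$ on $B_{r-2t}$, vanishes outside $B_{r-t}$, and has $|\nabla\chi|\le2/t$. Set
$$g_{i,j}=\bar f_{i,j}+\mathcal E_j^{1/2}\big(\chi h_i+(1-\chi)u_{i,j}\big),$$
and let $\Gamma'_{i,j}$ be its graph. For large $j$ this map is $1$-Lipschitz, and $\Gamma'_{i,j}-\Gamma_{i,j}$ is a cycle supported in $B_{r-t/2}$.

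By (4.1) and slicing, there is $r_j\in(r-t/2,r)$ with $\mathbf M(\partial(R_j\llcorner B_{r_j}))\le C\mathcal E_j/t$. The isoperimetric inequality gives an integral current $Z_j$, supported in $\overline B_{r_j}$, with the same boundary as $R_j\llcorner B_{r_j}$ and
$$\mathbf M(Z_j)\le C(\mathcal E_j/t)^{d/(d-1)}=o(\mathcal E_j).$$
Therefore $\sum_i\Gamma'_{i,j}\llcorner B_{r_j}+Z_j$ has the same boundary as $T_j\llcorner B_{r_j}$.

*Step 3: comparison.* These two currents take the same value on the constant form $\phi'$. Subtracting this value from (A2) gives
$$\int_{B_{r_j}}\big(1-\phi'(\vec T_j)\big)\,d\|T_j\|\le\sum_i\int_{\Gamma'_{i,j}\cap B_{r_j}}\big(1-\phi'(\vec\Gamma'_{i,j})\big)+2\mathbf M(Z_j)+C\Lambda_j .$$
Apply (2.2) on both sides:
$$\int_{B_\theta}\operatorname{dist}(\vec T_j,\boldsymbol\xi')^2\,d\|T_j\|\le C\sum_i\int_{P_i\cap B_r}|\nabla g_{i,j}-\mathcal E_j^{1/2}L_i|^2+o(\mathcal E_j).$$
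The integrand on the right is $\mathcal E_j$ times
$$\big|\chi(\nabla h_i-L_i)+(1-\chi)(\nabla u_{i,j}-L_i)+(h_i-u_{i,j})\otimes\nabla\chi\big|^2 .$$
The last term tends to zero in $L^2$. The middle term is supported in $B_r\setminus B_{r-2t}$, and $\nu_i(\partial B_r)=0$. Letting first $j\to\infty$ and then $t\to0$, we obtain
$$\limsup_j\ \mathcal E_j^{-1}\int_{B_\theta}\operatorname{dist}(\vec T_j,\boldsymbol\xi')^2\,d\|T_j\|\le C\sum_i\int_{P_i\cap B_{2\theta}}|\nabla h_i-L_i|^2\le C\theta^{d+2}.$$

Choose $\theta$ with $C\theta^2<\frac14$ and $(s\theta)^{1/2}\le\frac14$. Undoing the dilation, the required decay holds at radius $s\theta$ for large $j$. That ball is simple by the convergence of the measures $\mu_i$. This is a contradiction. ∎

### 4.1. Proof of Theorem 4

Let $T_j$ satisfy the hypotheses with $\varepsilon=1/j$. It suffices to prove the conclusion for large $j$ along a subsequence. Let $\boldsymbol\xi^0$ be the tuple of $\mathbf C$.

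Lower semicontinuity and the mass bound give $\|T_j\|\to\|\mathbf C\|$. So for every cutoff $\chi\ge0$,
$$c_0\int\chi\operatorname{dist}(\vec T_j,\boldsymbol\xi^0)^2\,d\|T_j\|\le\int\chi\,d\|T_j\|-T_j(\chi\phi)\to0 .$$
By Lemma 3.1, Assumption 3.3 holds with $\boldsymbol\xi^j=\boldsymbol\xi^0$ and $I=\{1,\dots,Q\}$.

Fix $x\in\overline B_2$. The ball $B_1(x)$ is simple for large $j$, and $\mathcal E:=E(T_j,\boldsymbol\xi^0,B_1(x))+j^{-1/2}$ tends to zero uniformly in $x$. Iterate Lemma 4.1 at $x$. We obtain radii $1=r_0>r_1>\cdots$ with $\theta_0\le r_{n+1}/r_n\le\frac12$, and tuples $\boldsymbol\xi^{(n)}$, such that
$$E(T_j,\boldsymbol\xi^{(n)},B_{r_n}(x))\le2^{-n}\mathcal E,\qquad|\boldsymbol\xi^{(n)}-\boldsymbol\xi^0|\le C\mathcal E^{1/4}.$$
The second bound keeps the tuples within $\rho/2$ of $\boldsymbol\xi^0$, so the iteration never stops. With monotonicity, it follows that
$$E(T_j,\boldsymbol\xi^0,B_r(x))\le C\mathcal E^{1/2}\qquad\text{for all }r\le1 .$$
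Hence $W_j$ is empty for large $j$. Parts (2) and (3) of Lemma 3.4 now give the theorem. ∎

## 5. Strict unions of planes

Assume (1.1). Discard the zero angles and relabel the others as $0<\theta_1\le\dots\le\theta_k<\pi$. Inequality (1.1) forces $k\ge3$.

We first work in $\mathbb R^{2k}=V_1\oplus\dots\oplus V_k$, where $V_j$ has an orthonormal basis $e_j,f_j$ with dual coordinates $x_j,y_j$. A *torus plane* is a plane of the form
$$\tau_t=\bigwedge_j(\cos t_j\,e_j+\sin t_j\,f_j).$$
Our two planes are $\xi_1=\tau_0$ and $\xi_2=\tau_\theta$.

A *polygon* is a tuple $u=(u_1,\dots,u_k)$ of unit imaginary quaternions with $e^{\theta_1u_1}\cdots e^{\theta_ku_k}=1$. Nance's form [Na] is
$$\phi_u=\operatorname{Re}\,(dx_1+u_1dy_1)\wedge\dots\wedge(dx_k+u_kdy_k).$$
It satisfies $\phi_u(\tau_t)=\operatorname{Re}(e^{t_1u_1}\cdots e^{t_ku_k})\le1$, with equality at $\xi_1$ and $\xi_2$. A single such form may calibrate many other planes, so we average.

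### 5.1. A family of polygons

**Lemma 5.1.** *For each $j<k$ there is a polygon in which $u_j$ and $u_{j+1}$ are linearly independent.*

*Proof.* Decrease $\theta_j$ slightly, keeping (1.1). We first find a polygon for the modified angles. It suffices to make the product of the first $k-1$ factors lie at distance $\theta_k$ from $1$ in $S^3$.

If each $u_l$ is $\pm\mathbf i$, this product is $e^{\mathbf i\sum\pm\theta_l}$. All steps have length at most $\theta_{k-1}$, so one choice of signs keeps the sum in $[-\theta_{k-1},\theta_{k-1}]$. Another choice moves forward until the sum reaches $[\theta_k,2\pi-\theta_k]$ and then stays there. This is possible by (1.1), and because that interval has length at least $2\theta_{k-1}$. The two choices give distances at most $\theta_k$ and at least $\theta_k$. Since $(S^2)^{k-1}$ is connected, the distance $\theta_k$ is attained.

In this polygon, the product $q$ of the factors $j$ and $j+1$ has distance from $1$ strictly between $\theta_{j+1}-\theta_j$ and $\theta_{j+1}+\theta_j\le\pi$, where $\theta_j$ is the original angle. We have
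$$\operatorname{Re}(e^{\theta_ju}e^{\theta_{j+1}u'})=\cos\theta_j\cos\theta_{j+1}-\sin\theta_j\sin\theta_{j+1}\langle u,u'\rangle .$$
So we can match $\operatorname{Re}q$ with $|\langle u,u'\rangle|<1$. After rotating $u$ and $u'$ together, the product equals $q$. ∎

For each $j<k$, take such a polygon. Put $a=\operatorname{Im}(e^{\theta_ju_j}e^{\theta_{j+1}u_{j+1}})$, so that
$$a=\sin\theta_j\cos\theta_{j+1}\,u_j+\cos\theta_j\sin\theta_{j+1}\,u_{j+1}+\sin\theta_j\sin\theta_{j+1}\,u_j\times u_{j+1}.\tag{5.1}$$
Rotating only $u_j$ and $u_{j+1}$ by a right angle about $a$ gives a second polygon. Let $\phi_0$ be the average of $\phi_u$ over these $2(k-1)$ polygons.

### 5.2. The planes calibrated by $\phi_0$

**Lemma 5.2.** *We have $\phi_0\le1$ on $\mathbf G$, with equality only at $\xi_1$ and $\xi_2$.*

*Proof.* *Torus planes.* Suppose that $\phi_0(\tau_t)=1$. Then $\prod_le^{t_lu_l}=1$ for every polygon of the family. Comparing the two polygons attached to $j$, we see that $\operatorname{Im}(e^{t_ju_j}e^{t_{j+1}u_{j+1}})$ is fixed by the rotation. So it is a multiple of $a$.

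Compare coefficients in (5.1). If the multiple is zero, then $\sin t_j=\sin t_{j+1}=0$. Otherwise $\cot t_j=\cot\theta_j$ and $\cot t_{j+1}=\cot\theta_{j+1}$. This holds for every $j$, so $t\equiv0$ or $t\equiv\theta$ modulo $\pi$. Hence $\tau_t$ is $\xi_1$ or $\xi_2$.

*Other planes.* We follow the proof of the torus lemma [DHM] and track the equality case. Call a plane *$j$-split* if it is the sum of one line in each of $V_1,\dots,V_j$ and a subspace of $V_{j+1}\oplus\dots\oplus V_k$. A $(k-1)$-split plane is a torus plane.

Let $m>0$ be the maximum of $\phi_0$ on $\mathbf G$. Suppose that a maximizer $\tau$ is $(j-1)$-split but not $j$-split. The singular value decomposition of the projection to $V_j$ gives
$$\tau=\upsilon\wedge(\cos\alpha\,v+\sin\alpha\,w)\wedge(\cos\beta\,v'+\sin\beta\,w')\wedge\omega,\qquad\alpha,\beta\in[0,\tfrac\pi2].$$
Here $\upsilon$ is the product of the first $j-1$ lines, and $v,v'$ is an orthonormal basis of $V_j$. The vectors $w,w'$ and the factors of $\omega$ are orthonormal in $V_{j+1}\oplus\dots\oplus V_k$.

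Put $\tau'=\upsilon\wedge v\wedge w'\wedge\omega$ and $\tau''=\upsilon\wedge w\wedge v'\wedge\omega$. Every monomial of $\phi_0$ has exactly one factor from $V_j$, so
$$m=\cos\alpha\sin\beta\,\phi_0(\tau')+\sin\alpha\cos\beta\,\phi_0(\tau'')\le m\sin(\alpha+\beta).$$
Thus $\alpha+\beta=\pi/2$. Both coefficients are positive, because $\tau$ is not $j$-split. Hence $\tau'$ and $\tau''$ are distinct $j$-split maximizers, and they share a $(k-2)$-plane. Iterating produces a torus maximizer, so $m=1$.

If some maximizer were not a torus plane, choose one with $j$ as large as possible. Then $\tau'$ and $\tau''$ are torus planes, so they are $\xi_1$ and $\xi_2$. But these two planes meet only at $0$, while $k-2\ge1$. ∎

**Lemma 5.3.** *The maximum of $\phi_0$ at $\xi_1$ is nondegenerate.*

*Proof.* On the unit $k$-vector of the graph $y=Ax$, we have
$$1-\phi_u=\tfrac12\Big|\sum_jA_{jj}u_j\Big|^2+\tfrac12\sum_{i<j}|A_{ij}u_i-A_{ji}u_j|^2+O(|A|^3).$$
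So it suffices to show that no nonzero $t\in\mathbb R^k$ satisfies $\sum_lt_lu_l=0$ for all polygons of the family.

Given such a $t$, compare the two polygons attached to $j$. The vector $t_ju_j+t_{j+1}u_{j+1}$ must be a multiple of $a$. By (5.1), $a$ is not in the span of $u_j$ and $u_{j+1}$. So $t_j=t_{j+1}=0$ for every $j$. ∎

### 5.3. Proof of Theorem 2

Let $\iota$ be the isometry that reflects each $V_j$ across the line at angle $\theta_j/2$. It exchanges $\xi_1$ and $\xi_2$. By Lemmas 5.2 and 5.3, the form $\frac12(\phi_0+\iota^*\phi_0)$ satisfies (S2) in $\mathbb R^{2k}$.

We restore the common directions one at a time. If $e$ is a new orthogonal unit vector, every plane can be written as $\tau=(ae+bw)\wedge\tau'$, with $a\in[0,1]$ and $w,\tau'$ orthogonal to $e$. Then $(e^*\wedge\phi)(\tau)=a\,\phi(\tau')$, and the calculation (2.1) shows that (S2) is preserved. It is also preserved by enlarging the ambient space.

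For (S1), write $P_i=X_i\oplus(P_1\cap P_2)$. Take a basis of the ambient space containing bases of $X_1$, $X_2$ and $P_1\cap P_2$. The monomials spanning $V(\xi_1)$ have at most one factor from $X_2$. Those spanning $V(\xi_2)$ have at least $k-1\ge2$. So the sum is direct, and the pair is strict.

Conversely, if the opposite strict inequality holds, the pair is not minimizing [La], so (S2) fails.

Suppose finally that equality holds. Then $k\ge2$, and the angles $\theta_1,\dots,\theta_{k-1},\pi-\theta_k$ sum to $\pi$. Lawlor's neck for these angles [La] is a smooth connected special Lagrangian submanifold asymptotic to the two oriented $k$-planes. Its dilates, multiplied by $P_1\cap P_2$, are calibrated and converge to $P_1+P_2$ with their mass. They are smooth and connected in $B_1$, so for small $\lambda$ they violate the conclusion of Theorem 4. Hence the pair is not strict. ∎

### 5.4. Unions of many planes

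**Lemma 5.4.** *For each $Q$ there is $k\ge3$ such that any $Q$ oriented $d$-planes with $\dim(P_l\cap P_i^\perp)\ge k$ for all $i\ne l$ form a strict union.*

*Proof.* The spaces $V(\xi_i)$ are mutually orthogonal, which gives (S1). Let $\phi=\sum_l\langle\xi_l,\cdot\rangle$.

Given $\tau$, choose $i$ maximizing $|\langle\xi_i,\tau\rangle|$. Let $s$ be the sum of the squared sines of the principal angles between $\tau$ and $P_i$. Then $|\langle\xi_i,\tau\rangle|\le e^{-s/2}$. The component of $\tau$ with at least $k$ factors in $P_i^\perp$ has squared norm at most $s^k/k!$. Therefore
$$\phi(\tau)\le\min\Big\{Qe^{-s/2},\ \langle\xi_i,\tau\rangle+Q\sqrt{s^k/k!}\Big\}.$$
If $s\ge s_0:=2\log(2Q)$, then $\phi(\tau)\le\frac12$.

On $[0,s_0]$ we have $e^{-s/2}\le1-bs$ for some $b=b(Q)>0$. For large $k$ we also have $Q\sqrt{s^k/k!}\le bs/2$ there. If $\langle\xi_i,\tau\rangle<0$, this gives $\phi(\tau)\le\frac12$. Otherwise
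$$1-\phi(\tau)\ge bs/2\ge\tfrac b4|\tau-\xi_i|^2 .$$
This proves (S2). ∎

## 6. Calibrating two curved sheets

Let $S_1,S_2$ be smooth oriented $d$-submanifolds through $p$, whose tangent planes meet in dimension $\ell=d-k$.

**Fact 6.1.** *There are coordinates $(x',x'',y,w)\in\mathbb R^k\times\mathbb R^k\times\mathbb R^\ell\times\mathbb R^{c-k}$ centered at $p$ in which*
$$S_1=\{x''=0,\ w=0\},\qquad S_2=\{x'=0,\ w=f(y)\},$$
*with $f(0)=0$ and $Df(0)=0$. If the submanifolds are analytic, so are the coordinates and $f$.*

*Proof.* Straighten $S_1$, and write $S_2$ as a graph $x'=a(x'',y)$, $w=b(x'',y)$, where $a$ and $b$ vanish to second order at $0$. Replace $x'$ by $x'-a(x'',y)$, and $w$ by $w-b(x'',y)+b(0,y)$. ∎

In these coordinates $S_1\cap S_2$ is the zero set of $f$ in $\mathbb R^\ell$.

**Lemma 6.2.** *If $S_1,S_2$ are minimal and their tangent planes at $p$ satisfy (1.1), then $S_1+S_2$ is calibrated near $p$ by a smooth closed form.*

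*Proof.* To each sheet attach tangential coordinates $z$ and normal coordinates $n$:
$$z=(x',y),\ \ n=(x'',w)\ \text{ for }S_1;\qquad z=(x'',y),\ \ n=(x',w-f(y))\ \text{ for }S_2 .$$
Orient $z$ positively. Let $\phi^0$ be the form with constant coefficients that equals, at $p$, the calibration given by Theorem 2.

*First correction.* Consider closed forms
$$\alpha_i=a(z)\,dz_1\wedge\dots\wedge dz_d+d\Big(\sum_bn_b\,\sigma_b\Big),$$
where the $\sigma_b$ are $(d-1)$-forms in the variables $z$. Along $S_i$, such a form can take arbitrary values on $V(\vec S_i)$. Choose it so that $\phi^0+\alpha_i=\langle\vec S_i,\cdot\rangle$ on $V(\vec S_i)$. Then $\alpha_i(p)=0$.

Every monomial of $\alpha_1$ contains at least $k-1\ge2$ of the differentials $dx'$, and these annihilate $TS_2$. So $\alpha_1$ vanishes on $V(\vec S_2)$. In the same way, $\alpha_2$ vanishes on $V(\vec S_1)$.

Put $\phi^1=\phi^0+\alpha_1+\alpha_2$. In the coordinates of $S_i$, let $D(z,n,A)$ be the area element minus $\phi^1$, evaluated on the plane $dn=A\,dz$. By construction, $D$ and $\partial_AD$ vanish where $n=0$ and $A=0$.

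Since $S_i$ is minimal and $\phi^1$ is closed, $n\equiv0$ solves the Euler–Lagrange equation of $D$. So $\partial_nD$ vanishes there too. By (S2), $\partial_A^2D$ is positive definite at $p$. Hence, near $p$ and for small $A$,
$$D\ge c_1|A|^2-C_1|n|^2 .$$

*Second correction.* In the coordinates of $S_i$, put
$$\beta_i=-d\big(|n|^2z_1\,dz_2\wedge\dots\wedge dz_d\big).$$
Let $\varrho$ be the distance to $p$. On a plane of slope $A$ over $S_i$, the form $\beta_i$ equals $-|n|^2+O(\varrho|n||A|)$. On a plane of slope $A$ over the other sheet it is $O(\varrho^2|A|^2)$, again because $k-1\ge2$.

Set $\phi=\phi^1+(C_1+1)(\beta_1+\beta_2)$. On planes of small slope over either sheet, the area element minus $\phi$ is at least
$$c_1|A|^2+|n|^2-C\varrho|n||A|-C\varrho^2|A|^2 .$$
This is nonnegative near $p$, and the deficit vanishes on the sheets themselves. On all remaining planes $\phi<1$ near $p$, because $\phi=\phi^0$ at $p$. ∎

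## 7. Proof of Theorems 1 and 3

### 7.1. Proof of Theorem 1

The statement is local, so we may regard a neighborhood of $p$ as part of a closed manifold. By Nash's theorem and Günther's perturbation theorem [Gü], there are smooth isometric embeddings of $g$ and $g_j$ into some $\mathbb R^N$ that converge in $C^2$. By Fact 2.1, the currents $T$ and $T_j$ are $\Lambda$-minimizing near $p$, with a common $\Lambda$. By Fact 2.2, the tangent cone remains strict in $\mathbb R^N$.

Fix a small $\lambda$, and take $\varepsilon$ from Theorem 4. Minimizing currents converge together with their mass. So one sufficiently large dilation at $p$ makes $T$, and $T_j$ for all large $j$, satisfy the hypotheses of Theorem 4.

We obtain $\lambda$-Lipschitz graphs whose masses add. Each graph is therefore area-minimizing on its own. For small $\lambda$, Allard's theorem and elliptic regularity show that it is smooth. Tangent planes of different graphs are distinct, so the sum is singular exactly where two graphs meet. This proves (1) and (2).

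If the metric is analytic, so is each sheet, by Morrey's theorem [Mo]. The singular set is then a finite union of intersections of analytic submanifolds. A real analytic set is a locally finite union of analytic manifolds, which proves (3). ∎

### 7.2. Proof of Theorem 3

By Theorems 1 and 2 and Fact 6.1, the singular set is the zero set of a map $f:\mathbb R^\ell\to\mathbb R^{c-k}$, which is analytic when the metric is. This proves (1), and one inclusion in each of (2) and (3).

For the reverse inclusions, Lemma 6.2 reduces the problem to finding two minimal sheets with the prescribed intersection. Take linear coordinates $(x',x'',y,w)$ adapted to $P_1,P_2$, in which the Euclidean metric is
$$|dx'|^2+2\langle dx',B\,dx''\rangle+|dx''|^2+|dy|^2+|dw|^2 .$$

*Analytic sets.* Write the given germ as $\{h=0\}$ with $h$ real analytic, and let $f=(h^2,0,\dots,0)$. Take $S_1=P_1$. Apply the Cauchy–Kovalevskaya theorem to the minimal surface system over $P_2$, with initial values $w=f(y)$ on the hyperplane $\{x''_k=0\}$ and all other Cauchy data zero.

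This gives a Euclidean minimal submanifold $S_2$, tangent to $P_2$ at $0$ and containing $\{(0,0,y,f(y))\}$. Near $0$ it is a graph over the variables $(x'',y)$, so this set is its entire intersection with $\{x''=0\}$. Hence $S_1\cap S_2=\{h=0\}$.

*Closed sets.* Here we adapt the idea of [L1]. Let $f=(h^2,0,\dots,0)$, where $h$ is smooth and has the given zero set. Let $S_1,S_2$ be as in Fact 6.1. For a function $b(y,w)$ with $b(0)=0$, consider the metric
$$g=|dx'|^2+2e^b\langle dx',B\,dx''\rangle+e^{2b}|dx''|^2+|dy|^2+|dw|^2 .$$

Translations in $(x',x'')$ are isometries, and so is $(x',x'')\mapsto-(x',x'')$. Hence the mean curvature vector of each sheet is invariant under its translations and has only $(y,w)$ components. It follows that $S_1$ is minimal. It also follows that $S_2$ is minimal exactly when the graph of $f$ is stationary for the weighted area $\int e^{kb}$ in $(y,w)$-space.

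This last condition says that $k\nabla^\perp b$ equals the mean curvature vector of the graph. We achieve it by choosing $b$ to vanish on the graph and to have this normal derivative. The metric $g$ is Euclidean at $0$, so the tangent cone is $P_1+P_2$, and the singular set is $\{h=0\}$. ∎
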